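\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CZ}{{\rm CZ}}
\newcommand{\Act}{\mathcal{A}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\hmu}{\hat\mu}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\ba}{\mathbf{a}}
\title{A growth dichotomy for Reeb dynamics\\ on the standard contact spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We show that a nondegenerate Reeb flow on a star-shaped hypersurface in
$\R^{2n}$ either has finitely many simple closed orbits, or has so many that
the sum of the reciprocals of their periods diverges. No convexity or index
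condition is assumed. The first case occurs if and only if the chain groups
of linearized contact homology have bounded rank. In particular, vanishing of
the differential forces finiteness in every dimension.
\end{abstract}
\parindent=0pt
\parskip=4pt

\section{Introduction}\label{sec:intro}

Let $Y\subset\R^{2n}$, $n\geq2$, be the smooth boundary of a compact domain
$W$ which is strictly star-shaped with respect to the origin. The form
$\lambda=\frac12\sum_j(x_jdy_j-y_jdx_j)$ restricts to a contact form on $Y$,
and every contact form for the standard structure on $S^{2n-1}$ is obtained in
this way. The period of a closed Reeb orbit $\gamma$ is its {\em action}
$\Act(\gamma)$. We write $\gamma^k$ for the $k$-th iterate of $\gamma$, and
call an orbit {\em simple} if it is not a proper iterate.

Throughout, $Y$ is {\em nondegenerate}: no closed orbit, simple or not, has
$1$ as a Floquet multiplier. Then only finitely many orbits have action below
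a given bound. Each orbit has a {\em Conley-Zehnder index} $\CZ(\gamma)$ and a
{\em mean index} $\hmu(\gamma)=\lim_k\CZ(\gamma^k)/k$. We call $Y$ {\em
dynamically convex} if $\CZ(\gamma)\geq n+1$ for all $\gamma$.

An iterate $\gamma^k$ of a simple orbit is {\em good} if
$\CZ(\gamma^k)-\CZ(\gamma)$ is even. Either all iterates of $\gamma$ are good,
and we set $\epsilon(\gamma)=2$, or exactly the odd ones are, and we set
$\epsilon(\gamma)=1$. Let $CC_d(Y)$ be the $\Q$-vector space spanned by the
good orbits of index $d$. Up to a shift of degree, these are the chain groups
of linearized contact homology. The homology is $\Q$ in the degrees
$n+1,n+3,\dots$ and zero otherwise (see~\cite{BO,GG} for a rigorous version
via equivariant symplectic homology). Thus {\em the differential vanishes} if
and only if each of these numbers is the index of exactly one good orbit and
there are no other good orbits. We use nothing else about the differential.

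Bourgeois, Cieliebak and Ekholm~\cite{BCE} proved that, for a dynamically
convex hypersurface in $\R^4$, the differential vanishes exactly when there
are two simple orbits. They conjectured that in $\R^{2n}$ there are $n$ simple
orbits when it vanishes, and infinitely many when it does not. The strongest
results on this dichotomy for $n\geq3$ are due to \c Cineli, Ginzburg and
G\"urel. If $Y$ is dynamically convex {\em and has finitely many simple
orbits}, they show that the differential vanishes~\cite[Theorem E]{CGG1}, and
that the number of simple orbits lies between $n$ and
$\max(n,2n-3)$~\cite[Theorem A]{CGG3}.

This leaves a gap on each side of the dichotomy. When the differential
vanishes, there are at most $n$ simple orbits with $\epsilon=2$~\cite{Gu}, but
it was not known that the total number is finite. When there are infinitely
many simple orbits, we know of no general lower bound for their growth if
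$n\geq3$.

We address both questions. In Section~\ref{sec:GH} we attach to each prime $p$
and each $t>0$ which is not an action a graded vector space $GH^*(t;\F_p)$. It
is the generating function counterpart of the symplectic homology of $W$ below
action $t$. Our main result is the following.

\begin{theorem}\label{thm:main}
For a nondegenerate star-shaped hypersurface $Y\subset\R^{2n}$ the following
are equivalent:
\begin{itemize}
\item[{\rm (i)}] There are finitely many simple closed Reeb orbits.
\item[{\rm (ii)}] The series $\sum_{\gamma\ {\rm simple}}1/\Act(\gamma)$
converges.
\item[{\rm (iii)}] $\sup_d\,\dim CC_d(Y)<\infty$.
\item[{\rm (iv)}] $\sup_t\,\dim GH^*(t;\F_p)<\infty$ for some (equivalently,
every) odd prime $p$.
\end{itemize}
Moreover, in this case all mean indices are positive, and for every odd
prime $p$
\begin{equation}\label{eq:res}
 \sum_{\gamma\ {\rm simple}}\frac{\epsilon(\gamma)}{\hmu(\gamma)}
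 =\max_t\,\dim GH^*(t;\F_p).
\end{equation}
The part of this sum coming from the orbits with any given ratio
$\hmu/\Act$ is an integer.
\end{theorem}

Combined with the results quoted above, this gives a quantitative form of the
dichotomy.

\begin{corollary}\label{cor:dich}
Let $Y\subset\R^{2n}$ be nondegenerate and star-shaped.
\begin{itemize}
\item[{\rm (a)}] If the differential vanishes, then the number of simple
orbits lies between $n$ and $\max(n,2n-3)$. In $\R^6$ it equals three.
\item[{\rm (b)}] If the differential does not vanish and $Y$ is dynamically
convex, then $\sum_{\gamma\ {\rm simple}}1/\Act(\gamma)=\infty$.
\end{itemize}
\end{corollary}

\begin{remark}
Let $\NN(T)$ be the number of simple orbits of action at most $T$. By
Theorem~\ref{thm:main} and partial summation, either $\NN$ is bounded or
$$
 \limsup_{T\to\infty}\ \NN(T)\,\frac{(\log T)^{1+\varepsilon}}{T}=\infty
 \qquad\text{for every }\varepsilon>0.
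$$
For example, $\NN(T)$ can never grow like $\log T$, or like $T^\alpha$ with
$0<\alpha<1$. The second alternative holds as soon as one orbit has
$\hmu\leq0$. That $\hmu<0$ forces infinitely many simple orbits was shown
in~\cite[Theorem B]{CGG2}. Equation~\eqref{eq:res} is an analogue, without
signs, of Viterbo's resonance relation~\cite{Vi2}.
\end{remark}

\begin{remark}
By~\cite[Theorem C]{CGG2}, finiteness of the number of simple orbits bounds
the dimension of the filtered symplectic homology $SH^t(W)$. The converse is
raised there as an open problem, even for nondegenerate flows with
$\dim SH^t(W)=1$ for all $t$. The implication (iv)$\Rightarrow$(i) is this
converse for $GH$. We do not prove that $GH$ and $SH$ are isomorphic, but the
case $\dim SH^t(W;\Q)=1$ follows from (iii), as we now explain.

In this case each action value is taken by at most one good orbit $\gamma$.
When $t$ passes it, the degree $d$ of $SH^t$ either moves from
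$\CZ(\gamma)-1$ to $\CZ(\gamma)+1$ or stays fixed. By the Gysin sequence the
equivariant homology below $t$ is $\Q$ in the degrees $d,d+2,\dots$, and
passing a good orbit changes one of its Betti numbers. So $d$ cannot stay
fixed. Hence the good orbits have distinct indices, and (iii) holds.
\end{remark}

\begin{remark}
We do not prove the whole conjecture of~\cite{BCE}. Part (a) of
Corollary~\ref{cor:dich} gives exactly $n$ orbits only for $n\leq3$, and part
(b) assumes dynamical convexity. Theorem~\ref{thm:main} itself requires only
nondegeneracy.
\end{remark}

\begin{remark}
The proof starts from two known principles: the uniform bound on the lifetime
of a homology class~\cite{GS}, and the Smith inequality, brought to Floer
theory in~\cite{Se,ShZ} and to the Hofer-Zehnder conjecture in~\cite{Sh}.
Combining them to find long action intervals on which the homology has maximal
dimension is an idea of~\cite{CGG1,CGG2}. Our generating functions follow
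Givental~\cite{Gi}, Th\'eret~\cite{Th} and Allais~\cite{Al}.

We add two steps. The first, Theorem~\ref{thm:GH}(e), uses the case of
equality in the Smith inequality to show that on such intervals every good
orbit raises the degree of one generator by two. This forces the counting
function of the good orbits to be nearly linear. The second is a mean square
estimate, which shows that infinitely many simple orbits would make this
function fluctuate too much.
\end{remark}

\section{Generating function homology}\label{sec:GH}

In this section we construct $GH$ and establish its properties. Fix a prime
$p$; all cohomology has coefficients in $\F_p$. We call $t>0$ {\em regular} if
it is not the action of a closed orbit. If $pt$ is regular, then so is $t$.
For regular $t$ we write
$$
 P_t(q)=\sum_d\dim GH^d(t;\F_p)\,q^d,\qquad D(t)=P_t(1).
$$
One-sided limits are denoted by $P_{t\pm}$ and $D(t\pm)$.

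\begin{theorem}\label{thm:GH}
There are finite dimensional graded vector spaces $GH^*(t;\F_p)$, locally
constant in the regular value $t$, and constants $A,C>0$ depending only on
$Y$, with the following properties.
\begin{itemize}
\item[{\rm (a)}] $|\hmu(\gamma)|\leq A\,\Act(\gamma)$ for every closed orbit.
\item[{\rm (b)}] For regular $t>C$ we have, coefficient by coefficient,
$$
 P_t(q)\leq(1+q)\sum_{t-C\leq\Act(\gamma)<t}q^{\CZ(\gamma)}.
$$
\item[{\rm (c)}] $D(t)\leq D(pt)$ whenever $pt$ is regular.
\item[{\rm (d)}] For $p=2$, the number of closed orbits of action $t$ is at
most $\frac12\bigl(D(t-)+D(t+)\bigr)$.
\item[{\rm (e)}] Let $p$ be odd and $N=\sup D<\infty$. Let $I$ be an open
interval of regular values on which $D=N$. Then for all $j\geq0$ we have $D=N$
at the regular values in $p^jI$, and for every $t\in p^jI$
$$
 P_{t+}(q)-P_{t-}(q)=(q-q^{-1})
 \sum_{\gamma\ {\rm good},\ \Act(\gamma)=t}q^{\CZ(\gamma)}.
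$$
\end{itemize}
\end{theorem}

\begin{proof}
{\bf Step 1: Generating functions.}
Let $H:\R^{2n}\to\R$ be positively homogeneous of degree two and equal to $1$
on $Y$. Put $\omega=d\lambda$ and define $X_H$ by $\omega(X_H,\cdot)=-dH$. Its
flow $\phi^t$ is positively homogeneous and restricts to the Reeb flow on $Y$.
Since $X_H$ is Lipschitz, there is $\tau>0$ such that for $|t|\leq\tau$ the
map $z\mapsto w=z+\phi^tz$ is a bi-Lipschitz homeomorphism, and a
diffeomorphism away from $0$. Set $f_t(w)=\frac12\omega(\phi^tz,z)$. Using
$d\phi^t(z)z=\phi^tz$ and $\omega(z,X_H)=2H$, one computes
\begin{equation}\label{eq:df}
 df_t(w)=\tfrac12\omega(\phi^tz-z,\cdot),\qquad \partial_tf_t(w)=-H(z).
\end{equation}
Thus $f_t(w)$ is $C^1$ in $(t,w)$, smooth for $w\neq0$, and $f_0=0$.

A {\em word} is a tuple $\bt=(t_1,\dots,t_m)\in[-\tau,\tau]^m$ of even length.
Its {\em total time} is $|\bt|=\sum t_j$, and it is {\em uniform} if all $t_j$
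are equal. On the space
$$
 E_m=\Bigl\{w\in(\R^{2n})^m\ \Big|\ \sum_j(-1)^jw_j=0\Bigr\},
 \qquad\dim E_m=2n(m-1),
$$
consider the homogeneous function
$$
 F_\bt(w)=\Omega(w)+\sum_jf_{t_j}(w_j),\qquad
 \Omega(w)=\frac12\sum_{i>j}(-1)^{i+j}\omega(w_i,w_j).
$$
It is nonincreasing in each $t_j$. It is unchanged when $\bt$ and $w$ are both
shifted cyclically by two places. For the concatenation of two words we have
\begin{equation}\label{eq:concat}
 F_{\bt\bt'}(w,w')=F_\bt(w)+F_{\bt'}(w')\quad\text{on }
 E_m\times E_{m'}\subset E_{m+m'}.
\end{equation}

Every $w\in E_m$ can be written as $w_j=v_j+v_{j+1}$, with indices modulo $m$,
and $v$ is unique up to adding $((-1)^jc)_j$ with $c\in\R^{2n}$. In these terms
$d\Omega(w)\xi=\frac12\sum_j\omega(v_j-v_{j+1},\xi_j)$. Write also
$w_j=z_j+\phi^{t_j}z_j$. By~\eqref{eq:df}, the point $w$ is critical if and
only if $v$ can be chosen with $v_{j+1}-v_j=\phi^{t_j}z_j-z_j$ for all $j$.
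This means $v_j=z_j$ and $z_{j+1}=\phi^{t_j}z_j$. So the critical points of
$F_\bt$ correspond to the fixed points $z_1$ of $\phi^{|\bt|}$. They all lie
in $\{F_\bt=0\}$. On the unit sphere of $E_m$, each closed orbit $\gamma$ of
action $|\bt|$ gives one critical circle $\Gamma_\gamma$. This circle is
parametrized by the underlying simple orbit, and $F_\bt$ is smooth near it.

\smallskip
{\bf Step 2: The Hessian.}
The Hessian of $F_\bt$ at a critical point is the quadratic form obtained by
the same construction from the linearized flow $\Phi$. Its nullity is the
dimension of the fixed space of the endpoint of $\Phi$. By the classical index
formula for generating functions~\cite{Vi1,Th}, its Morse index is
\begin{equation}\label{eq:index}
 n(m-1)+\CZ^-(\Phi),
\end{equation}
where $\CZ^-$ is the lower semicontinuous extension of $\CZ$. (The constant is
fixed by the trivial path: $\Omega$ has nullity $2n$ and signature zero, while
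$\CZ^-=-n$.)

Along $\gamma$, the path $\Phi$ is the sum of the linearized Reeb flow on the
contact structure and the identity on the plane spanned by $z$ and $X_H$.
Hence $\Gamma_\gamma$ is Morse-Bott in the unit sphere, and its negative
bundle $V_\gamma$ has rank $n(m-1)+\CZ(\gamma)-1$. This rank lies between $0$
and $2n(m-1)$, and $m$ can be any even number $\geq\Act(\gamma)/\tau$. Applying
this to high iterates proves (a) with $A=n/\tau$.

Let $\gamma$ be simple of action $T$, and let $\bt$ be uniform with total time
$kT$ and length $m$ divisible by $4k$. We claim that {\em $V_{\gamma^k}$ is
orientable if and only if $\gamma^k$ is good}.

Let $\Theta$ be the convex set of sequences $(\theta_j)_{j\in\Z}$ with
$\theta_{j+m}=\theta_j+kT$ and $|\theta_{j+1}-\theta_j|\leq\tau$. Each
determines a word $t_j=\theta_{j+1}-\theta_j$ and a critical point
$z_j=\gamma(\theta_j)$. The negative eigenspaces of the Hessians form a vector
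bundle over $\Theta$, which we orient. The shift $j\mapsto j+2$ lifts to this
bundle by permuting the $w_j$, and it multiplies the orientation by a constant
sign. So the shift $g$ by $l=m/k$ places, which is a multiple of four,
preserves the orientation.

At a point of $\Theta$ with uniform word, $g$ adds $T$ to every $\theta_j$.
This corresponds to going once around $\Gamma_{\gamma^k}$. Therefore the
monodromy of the orientation of $V_{\gamma^k}$ equals the determinant of $g$
on a fibre $V$, which is $(-1)^{\dim V-\dim V^g}$. By~\eqref{eq:concat}, the
fixed space $V^g$ is the negative eigenspace for $\gamma$ and the uniform word
of length $l$. Thus $\dim V-\dim V^g=n(m-l)+\CZ(\gamma^k)-\CZ(\gamma)$, and the
claim follows.

\smallskip
{\bf Step 3: Definition of $GH$.}
Let $X_\bt$ be the one-point compactification of the cone $\{F_\bt\leq0\}$. If
$t=|\bt|$ is regular, then $0$ is a regular value of $F_\bt$ on the unit
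sphere, so $X_\bt$ has the homotopy type of a finite complex. Define
$$
 GH^d(t;\F_p)=\widetilde H^{d+n(m-1)}(X_\bt).
$$
The words of length $m$ whose total time lies in a given interval of regular
values form a convex set, over which the $X_\bt$ form a locally trivial
family. So the group does not depend on the word of length $m$, and it is
locally constant in $t$. For the same reason, the map induced by the inclusion
$X_\bt\subset X_{\bt'}$ for $\bt\leq\bt'$ can be computed with uniform words.

To compare different lengths, put two zeros in front of $\bt$. A point of
$E_{m+2}$ is given by its first entry $w_1$ and its last $m$ entries $w'$,
which are unconstrained. With $c(w')=\sum_j(-1)^jw_j'$ we have
$$
 F_{(0,0)\bt}=\Omega(w')+\sum_jf_{t_j}(w'_j)+\tfrac12\omega(c(w'),w_1).
$$
Over the set where $c(w')\neq0$, the cone $\{F_{(0,0)\bt}\leq0\}$ is a bundle
of closed half-spaces, which has no cohomology with compact supports. Hence
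the inclusion
\begin{equation}\label{eq:stab}
 E_2\times\{F_\bt\leq0\}\subset\{F_{(0,0)\bt}\leq0\}
\end{equation}
induces an isomorphism in this cohomology. Since $\dim E_2=2n$, the groups
$GH^d$ do not depend on $m$.

Now let $t$ be an action value. Let $X_\pm$ be the spaces for the uniform
words of length $m$ and total time $t\pm\varepsilon$, with $\varepsilon$ small.
On the unit sphere, the function $F$ of a uniform word has negative derivative
with respect to the total time. So the total time at which $F$ vanishes at a
given point is a $C^1$ function on the region between $X_-$ and $X_+$. Its
critical set is the union of the circles $\Gamma_\gamma$ with
$\Act(\gamma)=t$. Near them it is smooth and Morse-Bott, with negative bundles
$V_\gamma$. Thus $X_+/X_-$ is homotopy equivalent to the wedge of the
suspended Thom spaces of the $V_\gamma$, and
\begin{equation}\label{eq:local}
 H^{d+n(m-1)}(X_+,X_-)\cong\bigoplus_{\Act(\gamma)=t}
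 H^{d-\CZ(\gamma)}(\Gamma_\gamma;o_\gamma),
\end{equation}
where $o_\gamma$ is the orientation system of $V_\gamma$. For $p=2$ every
summand has total dimension two, so the exact sequence of the pair gives (d).

\smallskip
{\bf Step 4: Proof of (b).}
The rotation $z\mapsto e^{it}z$ has generating function
$-\frac14\tan(t/2)|w|^2$. By~\eqref{eq:df} there is a small $c>0$ with
$f_t(w)\leq-\frac14\tan(ct/2)|w|^2$ for $0\leq t\leq\tau$. Put $C=2\pi/c$.

Let $\ba$ be a word of length $m=2k$ with nonnegative entries and $|\ba|>C$.
Then $F_\ba\leq Q$, where $Q$ is the quadratic form associated with a rotation
through a total angle greater than $2\pi$. By~\eqref{eq:index}, the index of
$Q$ is at least $n(m-1)+3n$. The subspace $Z=(E_2)^k\subset E_m$ has dimension
$nm$, and $Q\leq\Omega=0$ on it. So $Z$ is properly contained in a subspace
$Z'$ on which $F_\ba\leq Q\leq0$.

Let $\mathbf 0$ be the zero word of length $m$, and let $\bt$ be any word.
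By~\eqref{eq:concat}, the composition
$$
 Z\times\{F_\bt\leq0\}\subset\{F_{\mathbf 0\bt}\leq0\}
 \subset\{F_{\ba\bt}\leq0\}
$$
factors through $Z'\times\{F_\bt\leq0\}$. It is therefore null-homotopic on
one-point compactifications. The first inclusion induces an isomorphism
by~\eqref{eq:stab}, so the second induces zero.

Given a regular $t>C$, apply this with $|\ba|$ slightly larger than $C$ and
$|\bt|=t-|\ba|$ regular. It shows that $GH^*(t)$ is a quotient of the relative
cohomology between the times $t-|\ba|$ and $t$. Now (b) follows
from~\eqref{eq:local}.

\smallskip
{\bf Step 5: Smith theory.}
Let $G=\Z/p$ and $\Lambda=H^*(BG)$. We use the following facts~\cite[Chapter
VII, \S1]{Br}. For a pointed $G$-space $X$ as above we have
$\dim\widetilde H^*(X^G)\leq\dim\widetilde H^*(X)$. If equality holds, then the
forgetful map $\widetilde H_G^*(X)\to\widetilde H^*(X)$ from Borel cohomology
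is surjective.

If a word consists of $p$ copies of $\bt$, then $G$ acts on its space by
permuting the copies cyclically. By~\eqref{eq:concat} the fixed set is
$X_\bt$. This proves (c), and hence the first assertion of (e).

For the second assertion let $t\in p^jI$ be an action value. Use uniform words
of a length $m$ divisible by $4p^j$ times the product of the multiplicities of
the orbits of action $t$. Since $p$ is odd, Step 2 shows that only the good
orbits contribute to~\eqref{eq:local}. Write this group as $L^0\oplus L^1$,
where $L^i$ is the sum of the groups $H^i(\Gamma_\gamma)$. We claim that {\em
the image of the connecting map
$\delta:\widetilde H^*(X_-)\to H^{*+1}(X_+,X_-)$ lies in $L^0$}.

We use induction on $j$. For $j=0$ there are no action values, so let
$j\geq1$. The fixed pair $(X_+',X_-')$ of the $G$-action belongs to the time
$t/p\in p^{j-1}I$ and the length $m/p$. Both $X_-$ and $X'_-$ have cohomology
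of dimension $N$. Hence every $\alpha\in\widetilde H^*(X_-)$ lifts to a class
$\tilde\alpha\in\widetilde H_G^*(X_-)$. The Morse-Bott decomposition of Step 3
can be made equivariant. So $\delta\tilde\alpha$ has a component
$\beta\in H_G^*(\Gamma_\gamma)$ for each good $\gamma$, given by the
equivariant Thom isomorphism. We must show that the image of $\beta$ in
$H^1(\Gamma_\gamma)$ vanishes. A generator of $G$ acts on $\Gamma_\gamma$ by
the Reeb flow at time $\pm t/p$, so there are two cases.

{\bf Case 1:} $p$ does not divide the multiplicity of $\gamma$. Then $G$ acts
freely on $\Gamma_\gamma$. The forgetful map is the pullback under a $p$-fold
covering of circles, which is zero on $H^1$.

{\bf Case 2:} $\gamma=(\gamma')^p$. Then $\gamma'$ is good, $G$ acts trivially
on $\Gamma_\gamma=\Gamma_{\gamma'}$, and
$\beta=\beta_0\otimes1+\beta_1\otimes\vartheta$ with $\beta_i\in\Lambda$ and
$\vartheta$ a generator of $H^1(\Gamma_\gamma)$. We have
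$V_\gamma=V_{\gamma'}\oplus V'$, where $V'$ has no nonzero fixed vectors. Since
$p$ is odd, the isotypic summands of $V'$ are complex bundles over a circle,
and so they are trivial. Thus the equivariant Euler class $e$ of $V'$ is a
nonzero multiple of a power of the polynomial generator of $\Lambda$. It is not
a zero divisor.

The restriction of $\delta\tilde\alpha$ to $(X_+',X_-')$ has
$\gamma'$-component $e\beta$. On the other hand, this restriction lies in the
image of the connecting map of the fixed pair, tensored with $\Lambda$. By the
induction hypothesis $e\beta_1=0$, so $\beta_1=0$. This proves the claim.

Finally, $X_+$ and $X_-$ both have cohomology of dimension $N$, so the rank of
$\delta$ is half the dimension of $L^0\oplus L^1$. Hence the image of $\delta$
is exactly $L^0$. In the exact sequence of the pair, each good $\gamma$
therefore removes one generator of degree $\CZ(\gamma)-1$ and adds one of
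degree $\CZ(\gamma)+1$. This is (e).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

From here on we use only Theorem~\ref{thm:GH} and standard properties of the
Conley-Zehnder index. We first compare the dimension of $GH$ with the counting
function of the good orbits, and then estimate the fluctuations of this
function.

\subsection{Counting functions}

List the simple orbits as $\gamma_1,\gamma_2,\dots$, and put
$T_i=\Act(\gamma_i)$ and $\rho_i=\hmu(\gamma_i)/T_i$. We call $\rho_i$ the {\em
slope} of $\gamma_i$ and of its iterates. By Theorem~\ref{thm:GH}(a) and the
standard bound for the mean index~\cite{SZ},
\begin{equation}\label{eq:slope}
 |\rho_i|\leq A,\qquad|\CZ(\gamma_i^k)-\rho_i\,kT_i|\leq n-1.
\end{equation}
The number of good iterates of $\gamma_i$ with action at most $t$ is
$$
 S_i(t)=\begin{cases}
 \lfloor t/T_i\rfloor&\text{if }\epsilon(\gamma_i)=2,\\
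 \lfloor t/(2T_i)+1/2\rfloor&\text{if }\epsilon(\gamma_i)=1.
 \end{cases}
$$
So $S_i(t)-\epsilon(\gamma_i)t/(2T_i)$ is periodic and bounded by $1$. Put
$$
 S=\sum_iS_i,\qquad\sigma_R=\sum_{i>R}\frac1{T_i},\qquad\sigma=\sigma_0.
$$

Suppose that $\sigma<\infty$. Then $\NN(T)=o(T)$. An interval $J$ contains the
actions of at most $|J|/T_i+1$ iterates of $\gamma_i$, and of none if
$T_i>\sup J$. Hence, for a fixed bounded interval $I\subset(0,\infty)$ and
$j\to\infty$,
\begin{equation}\label{eq:tail}
 \#\{(i,k)\mid i>R,\ kT_i\in p^jI\}\leq\bigl(\sigma_R+o(1)\bigr)\,|p^jI|.
\end{equation}
The same bound holds if $p^jI$ is enlarged by a fixed amount.

Call two simple orbits {\em commensurable} if the ratio of their actions is
rational.

\begin{lemma}\label{lem:bounded}
Suppose that $\sigma<\infty$. Then $D(t)\leq2C\sigma$ for every prime $p$ and
every regular $t$. Moreover, each commensurability class of simple orbits is
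finite.
\end{lemma}

\begin{proof}
Let $I$ be an interval of regular values containing $t$. By
Theorem~\ref{thm:GH}(c) we have $D\geq D(t)$ almost everywhere on $p^jI$. By
Theorem~\ref{thm:GH}(b), each closed orbit contributes at most $2C$ to the
integral of $D$. So~\eqref{eq:tail} gives
$$
 D(t)\,|p^jI|\leq\int_{p^jI}D\leq2C\bigl(\sigma+o(1)\bigr)|p^jI|,
$$
and the first assertion follows as $j\to\infty$.

Any $k$ commensurable simple orbits have iterates with a common action. By
Theorem~\ref{thm:GH}(d) and the first assertion for $p=2$, we get
$k\leq2C\sigma$.
\end{proof}

\subsection{Intervals of maximal dimension}

In this subsection $p$ is odd and $N=\sup D<\infty$. Choose an interval
$I=(a,b)$ of regular values, with $a>0$, on which $D=N$. Put $J_j=p^jI$ and
$B=n+AC$.

\begin{lemma}\label{lem:sum}
The series $\sigma$ converges.
\end{lemma}

\begin{proof}
The derivative $P_t'(1)$ is the sum of the degrees of the $N$ generators of
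$GH^*(t)$. By Theorem~\ref{thm:GH}(e), the difference $P_t'(1)-2S(t)$ is
constant on $J_j$. By Theorem~\ref{thm:GH}(b) and~\eqref{eq:slope}, we have
$|P'_t(1)|\leq N(At+n)$ for $t>C$. Comparing the two ends of $J_j$ gives, for
each $R$ and large $j$,
$$
 \sum_{i\leq R}\Bigl(\frac{p^j(b-a)}{T_i}-4\Bigr)\leq2N(Ap^jb+n).
$$
Divide by $p^j$ and let first $j$ and then $R$ tend to infinity.
\end{proof}

For fixed $R$ and $\rho\in\{\rho_1,\dots,\rho_R\}$, let $S^\rho$ be the sum of
the $S_i$ with $i\leq R$ and $\rho_i=\rho$.

\begin{lemma}\label{lem:bands}
For each $R$ there is $t_R>C$ with the following property. Let
$[t,t']\subset J_j$ with $t\geq t_R$, and suppose that every closed orbit with
action in $[t-C,t']$ is an iterate of one of $\gamma_1,\dots,\gamma_R$. Then
there are integers $N_\rho\geq0$ with sum $N$, and constants $c_\rho$, such
that
$$
 |2S^\rho(s)-N_\rho\,\rho s-c_\rho|\leq N_\rho B
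$$
for all regular $s\in[t,t']$ and all $\rho\in\{\rho_1,\dots,\rho_R\}$.
\end{lemma}

\begin{proof}
Choose $t_R$ so that for $s\geq t_R$ the {\em bands} $[\rho s-B,\rho s+B]$ of
the different slopes are pairwise disjoint. Let $s\in[t,t']$ be regular. By
Theorem~\ref{thm:GH}(b) and~\eqref{eq:slope}, every degree in which $GH^*(s)$
is nonzero lies in one of the bands. Let $N_\rho(s)$ be the number of
generators in the band of $\rho$, and $M_\rho(s)$ the sum of their degrees.

Between two action values the degrees do not change. Since the bands are
closed, disjoint and vary continuously, each degree stays in the same band. At
an action value, Theorem~\ref{thm:GH}(e) says that a good orbit $\gamma$ of
slope $\rho$ replaces the degree $\CZ(\gamma)-1$ by $\CZ(\gamma)+1$. Both lie
in the interior of the band of $\rho$, by~\eqref{eq:slope}. Hence $N_\rho$ and
$M_\rho-2S^\rho$ are constant on $[t,t']$. The lemma follows because
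$|M_\rho(s)-N_\rho\,\rho s|\leq N_\rho B$.
\end{proof}

\subsection{Second differences}

The slopes $N_\rho\rho$ in Lemma~\ref{lem:bands} may depend on the interval. We
eliminate them by taking second differences. For $h>0$ put
$$
 \Delta_hf(t)=f(t+2h)-2f(t+h)+f(t).
$$
We write $\langle f\rangle$ for the limit of the averages of $f$ over intervals
whose length tends to infinity. This limit exists, independently of the
position of the intervals, for all functions below, since they are piecewise
continuous functions of a linear flow on a torus, with no flow line inside the
set of discontinuities. If $f$ and $f'$ are periodic with incommensurable
periods, then $\langle ff'\rangle=\langle f\rangle\langle f'\rangle$ by
equidistribution.

The function $\Delta_hS_i$ has period $2T_i$. It is the difference of the
numbers of good iterates of $\gamma_i$ in two adjacent action intervals of
length $h$. Therefore
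\begin{equation}\label{eq:small}
 \langle\Delta_hS_i\rangle=0,\qquad|\Delta_hS_i|\leq1,\qquad
 \langle|\Delta_hS_i|\rangle\leq2h/T_i.
\end{equation}

\begin{lemma}\label{lem:classes}
Let $p$ be odd and $N=\sup D<\infty$. Then there are at most $8N^2B^2$
commensurability classes of simple orbits.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:sum} and~\ref{lem:bounded}, we have $\sigma<\infty$ and all
classes are finite. Choose $M$ distinct classes $K_1,\dots,K_M$. For each
$\nu$, write
$$
 \sum_{\gamma_i\in K_\nu}S_i(t)=\alpha_\nu t+\beta_\nu+\psi_\nu(t),
$$
where $\alpha_\nu>0$ and $\psi_\nu$ is periodic with mean zero. The left hand
side is an integer, so
$|\psi_\nu(t)|\geq{\rm dist}(\alpha_\nu t+\beta_\nu,\Z)$. Hence
\begin{equation}\label{eq:var}
 \langle\psi_\nu^2\rangle\geq\tfrac1{12}.
\end{equation}

Fix $h$ and put $g=\sum_\nu\Delta_h\psi_\nu$. We first show that
\begin{equation}\label{eq:L2}
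 \langle g^2\rangle\leq4N^2B^2.
\end{equation}
Take $R_0\leq R$ with $R$ so large that the chosen classes are contained in
$\{\gamma_1,\dots,\gamma_R\}$, and put $G_R=\sum_{i\leq R}\Delta_hS_i$. If
$\gamma_i$ lies in none of the chosen classes, then
$\langle g\,\Delta_hS_i\rangle=0$ by incommensurability. Thus
$$
 \langle g^2\rangle=\langle g\,G_R\rangle.
$$

We compute the right hand side by averaging over $J_j$. Call $t\in J_j$ {\em
exceptional} if $[t-C,t+2h]$ is not contained in $J_j$, or if it contains the
action of an iterate of some $\gamma_i$ with $i>R$. By~\eqref{eq:tail}, the
exceptional points make up a proportion at most $(2h+C)\sigma_R+o(1)$ of $J_j$.
For large $j$, Lemma~\ref{lem:bands} applies at almost every other point and
gives
$$
 |G_R(t)|\leq\sum_\rho|\Delta_hS^\rho(t)|\leq\sum_\rho2N_\rho B=2NB.
$$
At exceptional points we use
$|G_R|\leq R_0+\sum_{R_0<i\leq R}|\Delta_hS_i|$ and~\eqref{eq:small}. Letting
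$j\to\infty$ we obtain
$$
 \langle g^2\rangle\leq2NB\,\langle|g|\rangle
 +\sup|g|\cdot\bigl(R_0(2h+C)\sigma_R+2h\,\sigma_{R_0}\bigr).
$$
Let first $R$ and then $R_0$ tend to infinity. The last term disappears, and
\eqref{eq:L2} follows from $\langle|g|\rangle\leq\langle g^2\rangle^{1/2}$.

Now let $k_\nu(h)=\langle\psi_\nu(\cdot+h)\,\psi_\nu\rangle$. This is a
periodic function of $h$ with mean zero. Different classes are orthogonal, so
$$
 \langle g^2\rangle=\sum_\nu\langle(\Delta_h\psi_\nu)^2\rangle
 =\sum_\nu\bigl(6k_\nu(0)-8k_\nu(h)+2k_\nu(2h)\bigr).
$$
The bound~\eqref{eq:L2} does not depend on $h$. Averaging over $h$ and
using~\eqref{eq:var}, we get
$M/2\leq6\sum_\nu\langle\psi_\nu^2\rangle\leq4N^2B^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:dich}}

Clearly (i) implies (ii). By Lemma~\ref{lem:bounded}, (ii) implies (iv) for
every odd prime. Suppose that (iv) holds for one odd prime. By
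Lemmas~\ref{lem:sum} and~\ref{lem:bounded} every commensurability class is
finite, and by Lemma~\ref{lem:classes} there are finitely many classes. So (i)
holds. Thus (i), (ii) and (iv) are equivalent.

Next assume (i), let $p$ be any odd prime, and let $R$ be the number of simple
orbits. For large $j$, Lemma~\ref{lem:bands} applies to every closed
subinterval of $J_j$. Take such subintervals with lengths tending to infinity,
and pass to a subsequence along which the integers $N_\rho$ are constant.
Comparing the rates of growth in Lemma~\ref{lem:bands} gives
$$
 \sum_{\rho_i=\rho}\frac{\epsilon(\gamma_i)}{T_i}=N_\rho\,\rho
$$
for every slope $\rho$. The left hand side is positive, so $\rho>0$. Dividing
by $\rho$ yields $\sum_{\rho_i=\rho}\epsilon(\gamma_i)/\hmu(\gamma_i)=N_\rho$.
Since $\sum_\rho N_\rho=N$, this proves~\eqref{eq:res} and the other assertions
at the end of the theorem.

Because all slopes are positive, \eqref{eq:slope} bounds the number of iterates
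of $\gamma_i$ of any given index by $2(n-1)/\hmu(\gamma_i)+1$. So (i) implies
(iii). Conversely, suppose that $\dim CC_d(Y)\leq m_0$ for all $d$.
By~\eqref{eq:slope}, the orbits of action at most $t$ have indices in
$[-At-n,At+n]$. Hence for every $R$
$$
 \sum_{i\leq R}\Bigl(\frac t{2T_i}-1\Bigr)\leq S(t)\leq m_0(2At+2n+1).
$$
Dividing by $t$ and letting first $t$ and then $R$ tend to infinity gives
$\sigma\leq4m_0A$. Thus (iii) implies (ii), and Theorem~\ref{thm:main} is
proved.

For Corollary~\ref{cor:dich}(a), vanishing of the differential implies (iii),
so there are finitely many simple orbits. These are good, so their indices are
at least $n+1$. The iteration inequality
$\CZ(\gamma^{k+1})\geq\CZ(\gamma^k)+\CZ(\gamma)-(n-1)$, see~\cite{Lo}, then
shows that $Y$ is dynamically convex. The bounds on the number of simple orbits
now follow from~\cite[Theorem A]{CGG3}.

For (b), suppose that the series converges. Then there are finitely many simple
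orbits by Theorem~\ref{thm:main}, and the differential vanishes
by~\cite[Theorem E]{CGG1}. This contradicts the hypothesis.\qed

\end{document}
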